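\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\AVR}{\operatorname{AVR}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}
\setlength\parindent{0pt}
\setlength\parskip{5pt}

\title{No gap at infinity: nonnegative Ricci and compactly supported curvature}
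\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every even dimension $n\geq 4$ we construct a complete manifold with nonnegative Ricci curvature and Euclidean volume growth which is not flat, but which is isometric to a flat cone outside a compact set. No such manifold exists in odd dimensions. Thus the global smallness of the curvature concentration in the gap theorems of Chan \& Lee and Martens cannot be replaced by any decay condition at infinity, and the topological hypotheses in rigidity theorems of Schroeder \& Strake and Hang \& Wang cannot be dropped. The proof shrinks a lower-dimensional example along a ray of a cone, and removes the resulting negative Ricci curvature by a large number of small surgeries.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

A gap theorem says that a complete manifold with a sign on its curvature is flat as soon as it has little curvature. In the classical results of Mok, Siu \& Yau \cite{MSY} and Greene \& Wu \cite{GW}, and in Ni's optimal theorem for nonnegative bisectional curvature \cite{Ni}, the curvature only has to be small \emph{at infinity}. When just the Ricci curvature has a sign, one has the following result, in which smallness is measured over the whole manifold. It is due to Chan \& Lee \cite{ChanLee}, and in this quantitative form to Martens. We write $\AVR(g)$ for the asymptotic volume ratio.

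\begin{thm}[{\cite[Theorem 1.2]{Martens}}]\label{gap}
For $n\geq 4$ there is $\ep(n)>0$ such that a complete $(M^n,g)$ with $\Rc_g\geq 0$, $\AVR(g)>0$ and
\[
\int_M|\Rm|^{\frac n2}\,dV_g\leq \ep(n)\AVR(g)
\]
is isometric to $\R^n$.
\end{thm}

Is there a version of Theorem \ref{gap} which only looks at infinity? The curvature of the Eguchi--Hanson metric decays like $r^{-6}$, so a fast rate would be needed. The strongest possible hypothesis is that the curvature vanish outside a compact set, and in many cases this does force flatness. If the end is simply connected, volume comparison applies. If $n$ is odd, finiteness of $\int|\Rm|^{n/2}$ already suffices, by Cheeger \cite[Theorem 6.10]{Cheeger} and Colding \cite{Colding}. If $g$ is K\"ahler, it is Ricci flat by Ni, Shi \& Tam \cite{NST} (see Liu \cite{Liu} for more recent results), and so flat by analyticity. For manifolds with boundary there is the following.

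\begin{thm}[Schroeder \& Strake {\cite[Theorem 1]{SS}}]\label{SSthm}
Let $M$ be compact with $\Rc\geq 0$ and convex boundary, and flat near $\partial M$. If $\partial M$ is simply connected, or if $\partial M$ is even-dimensional and strictly convex somewhere, then $M$ is flat.
\end{thm}

See Hang \& Wang \cite{HW1} for a refinement. These results leave out the Riemannian case in even dimensions, with an end that is not simply connected. We show that rigidity fails there.

\begin{thm}\label{main}
For every even $n=2m\geq 4$ there is a complete connected smooth Riemannian manifold $(M^n,g)$, with a nonempty bounded open set $M^\circ$, such that $\Rc_g>0$ on $M^\circ$ and
\[
(M\setminus M^\circ,g)\ \text{ is isometric to }\ \{z\in\CC^m:|z|\geq R\}/\Gamma .
\]
Here $R>0$, and $\Gamma\subset U(m)$ is a finite cyclic group acting freely on the unit sphere. In particular $\Rc_g\geq 0$, $\AVR(g)=1/|\Gamma|$, and $\Rm$ has compact, nonempty support.
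\end{thm}

Rounded cones give examples when $n=2$. So a complete nonflat $n$-manifold with $\Rc\geq 0$, Euclidean volume growth and compactly supported curvature exists \emph{if and only if $n$ is even}. In even dimensions no rate of curvature decay implies flatness, or even Ricci flatness. The same phenomenon occurs for the other two space forms.

\begin{cor}\label{spaceforms}
With $n$ and $\Gamma$ as in Theorem \ref{main}, there exist smooth non-Einstein $n$-manifolds of each of the following kinds:
\begin{enumerate}[(i)]
\item compact, with $\Rc\geq 0$, and isometric near the boundary to the Euclidean unit ball modulo $\Gamma$;
\item compact, with $\Rc\geq n-1$, and isometric near the boundary to the round hemisphere modulo $\Gamma$;
\item complete, with $\Rc\geq-(n-1)$, and isometric to $\mathbb H^n/\Gamma$ outside a compact set.
\end{enumerate}
\end{cor}

Part (i) shows that strict convexity does not suffice in Theorem \ref{SSthm} when $\partial M$ is odd-dimensional. Hang \& Wang \cite{HW2} proved that a compact manifold with $\Rc\geq n-1$, whose boundary is convex and isometric to the unit sphere, is a hemisphere. Part (ii) shows that there is no such rigidity for spherical space forms.

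The closest earlier construction is that of Zhou \cite{Zhou}. For every finite $\Gamma$ acting freely on $S^3$ he finds a $4$-manifold with $\Rc\geq 0$ asymptotic to the cone over $S^3_\delta/\Gamma$, for some small radius $\delta$. Such a cone has Ricci curvature of size $r^{-2}$ available to absorb errors, whereas a flat cone has none. Zhou asks when $\delta=1$ is possible. Theorem \ref{main} suggests a sharper question, which we do not answer.

\begin{question}
Which groups $\Gamma$ can occur in Theorem \ref{main}?
\end{question}

Our proof is an induction on the dimension in a class of orbifolds. A \emph{cap} is a complete connected Riemannian orbifold $N$, with a bounded open set $N^\circ$ (the \emph{core}) on which $\Rc>0$, such that the complement of some compact subset of $N^\circ$ is isometric to
\be\label{end}
\big(\{z\in\CC^m: r=|z|>R_0\}/G,\; e^{-2F(r)}|dz|^2\big).
\ee
Here $G\subset U(m)$ is finite but need not act freely. We require that $N\setminus N^\circ=\{r\geq R\}$ for some $R>R_0$, that $F=0$ for $r\geq R$, and that $0<F\ll -F'\ll F''$ as $r\uparrow R$. We call \eqref{end} the \emph{end} of $N$.

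Given integers $k_2,k_3,\dots$, put $q_1=6$ and $q_j=k_jq_{j-1}$. Let $S^1$ act on $\CC^m$ with weights
\be\label{weights}
(3,\,2,\,q_2,\,\dots,\,q_{m-1}).
\ee

\begin{thm}\label{main2}
For any $m\geq 2$ and $k_*$, there are integers $k_2,\dots,k_m\geq k_*$ and a cap $N^{2m}$ with an isometric circle action, such that:
\begin{enumerate}[(i)]
\item $G=\Z_{q_m}\subset S^1$, and on the end the action is that of $S^1/\Z_{q_m}$;
\item the action is free outside its fixed set, and near a fixed point it is equivariantly diffeomorphic to the standard rotation of the first factor of $\CC\times Z$, for some orbifold $Z$;
\item there are closed invariant co-oriented suborbifolds $D_1,D_2$, equal to $\{z_1=0\}$ and $\{z_2=0\}$ on the end, such that $(N,D_1,D_2)$ is locally diffeomorphic to $(\CC^m\setminus 0)/\Z_{q_m}$ with these two co-oriented hyperplanes.
\end{enumerate}
\end{thm}

Let us describe the inductive step. If $N$ is a cap, then $N\times\CC$ has $\Rc\geq 0$, but its curvature extends to infinity along $\CC$. We shrink $N$ by a factor $\lambda(\rho)$, where $(\rho,\phi)$ are polar coordinates on $\CC$. This can be done without changing the flat region at all, and it creates Ricci curvature along $\CC$ which is, to leading order, a nonnegative multiple of $\nabla^2\lambda$. For $\lambda$ convex and decreasing, the radial direction is good and the angular direction is bad. The bad direction is close to the unit tangent $\xi$ of the circle action. We show that many small surgeries replace the Ricci tensor, in effect, by
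\be\label{effective}
\Rc+\mu\,(\xi\otimes\xi-\Pi),
\ee
where $\mu\geq 0$ is a prescribed density and $\Pi$ is the metric on a $3$-plane orthogonal to $\xi$. This moves curvature from the core of $N$, where there is a surplus, into the bad direction. A small conformal change then spreads positive Ricci curvature over a large ball. Once $N$ has become tiny, it can be brought to an end inside that ball.

Surgery on a short circle preserving $\Rc>0$ goes back to Sha \& Yang \cite{ShaYang} and Anderson \cite{Anderson}, and surgeries on finer and finer nets appear in Hupp, Naber \& Wang \cite{HNW}. Here the surgeries are used to \emph{create} positivity. The extra term in \eqref{effective} is analogous to the one found by Cioranescu \& Murat \cite{CiMu} for perforated domains.

The paper is arranged as follows. In section \ref{secdeduce} we deduce Theorem \ref{main} from Theorem \ref{main2}. Section \ref{secglue} contains a gluing lemma for positive Ricci curvature. In section \ref{secholes} we justify \eqref{effective}. In section \ref{secshrink} we compute the curvature of a shrinking cap, and also prove Corollary \ref{spaceforms}. In section \ref{secproof} we prove Theorem \ref{main2}. Whenever a circle acts, all choices are made invariantly.

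\section{Proof of Theorem \ref{main} from Theorem \ref{main2}}\label{secdeduce}

We first twist the circle bundle so that the end becomes smooth, and then blow up the remaining singularities. The only metric input is Corollary \ref{blowup} below: inside a region with $\Rc>0$, a compact suborbifold with normal cone $\CC^l/\Z_k$ (scalar action, $k\geq l$) can be blown up keeping $\Rc>0$.

\begin{proof}[Proof of Theorem \ref{main} (assuming Theorem \ref{main2})]
Take $N$ from Theorem \ref{main2} with $k_*=m+1$.

\textbf{Step 1 (Twisting).} By (ii), the orbit space $B$ is an orbifold whose boundary is the fixed set. Over the interior of $B$, $N$ is a principal circle bundle $E$, and $g=g_B+A^2\theta^2$ for a connection $\theta$. We identify circle bundles with Hermitian line bundles. Then $E$ extends to $\partial B$ as the normal bundle of the fixed set, and the local groups of $B$ act trivially on $E$.

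The $D_i$ define orbifold line bundles $\sO(D_i)$ on $B$. Put $E'=\sO(D_2)\otimes\sO(D_1)^{-1}$. By (iii), each local group is $\Z_q\subset S^1$ with $q\in\{1,2,3,q_2,\dots,q_{m-1}\}$, and it acts on $E'$ with weight $\pm(3-2)=\pm1$. Over the end, the sections $z_1,z_2$ identify $E'$ with the circle bundle $\{r>R_0\}\to B$, so that $E=(E')^{q_m}$ there.

Fix $R_1\in(R_0,R)$. Choose a connection $\alpha$ on $E'$ which is pulled back from $\partial B$ near $\partial B$ and equals $\theta/q_m$ for $r\geq R_1$. For large $k$ put $K=kq_m+1$, and give the circle bundle $E^k\otimes E'$ the metric
\[
g_k=g_B+c_k^2A^2k^{-2}(k\theta+\alpha)^2 .
\]
Here $c_k$ is a function on $B$ equal to $1$ off the end and to $kq_m/K$ for $r\geq R_1$, with $c_k\to 1$ smoothly. The part $r\geq R_1$ is then exactly
\[
\big(\{r\geq R_1\}/\Z_K,\;e^{-2F}|dz|^2\big).
\]
The group $\Gamma=\Z_K$ acts freely, as $K$ is prime to all the weights \eqref{weights}.

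In local uniformizing charts $g_k=g_B+c_k^2A^2(\theta+\alpha/k)^2$. This converges smoothly to $g$, including along the fixed set, because $A^2\theta$ and $A^2$ are smooth on $N$. So $\Rc_{g_k}>0$ over the core for large $k$. The total space has cone angle $2\pi/k$ along $\partial B$, which we remove by Corollary \ref{blowup} with $l=1$.

Over the interior of $B$ the result is a manifold, since the local groups act freely on the fibres. Its singular set is therefore compact and lies in the core. At a singular point the group is one of the above $\Z_q$. It acts with weight $1$ on the fibre coordinate $z_0$ (after conjugating $z_0$ if necessary), and with weights $3,2,q_2,\dots$ on those of $z_1,z_2,z_3,\dots$ on which it acts nontrivially.

\textbf{Step 2 (Blowing up).} Let $e_1\mid e_2\mid\dots\mid e_s$ be integers greater than $1$. Say that an orbifold has \emph{type} $(e_1,\dots,e_s)$ if each nontrivial local group is some $\Z_{e_j}$, acting on $\R^a\times\CC^b$ trivially on $\R^a$ and with weights among $1,e_1,\dots,e_{j-1}$ on $\CC^b$. Signs of weights do not matter, as we may conjugate coordinates. These linear models have the given type at all of their points.

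First blow up $\{z_0=z_1=0\}$, whose normal cone is $\CC^2/\Z_2$. Its normal bundle is the sum of two oriented planes, which are orthogonal by circle invariance. The coordinates and weights in the two charts of the blow-up are
\[
(z_1/z_0,\,z_0^2,\,z_2,\,z_3,\dots):\ (2,2,2,q_2,\dots),\qquad
(z_0/z_1,\,z_1^2,\,z_2,\,z_3,\dots):\ (-2,6,2,q_2,\dots).
\]
Dividing by the ineffective $\Z_2$, we get an orbifold of type $(3,q_2/2,\dots,q_{m-1}/2)$ with at most three weights equal to $1$.

Now take any orbifold of type $(e_1,\dots,e_s)$ with $e_1\geq 3$. Its singular set is the suborbifold where the $l$ coordinates of weight $1$ vanish, and the normal cone is $\CC^l/\Z_{e_1}$. The element that rotates by the angle $2\pi/e_1$ determines an orthogonal complex structure up to sign. Blowing up replaces the weights $(1,\dots,1)$ by $(0,\dots,0,e_1)$, so the result has type $(e_2/e_1,\dots,e_s/e_1)$.

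In our case the successive values of $e_1$ are $3,k_2,\dots,k_{m-1}$. At the first stage $l\leq3$, and always $l\leq m$. So Corollary \ref{blowup} applies each time, and we arrive at a manifold. It is still a cap, with $G=\Gamma$.
\end{proof}

\section{Gluing under positive Ricci curvature}\label{secglue}

For a function $F$ on an $n$-dimensional orbifold write $\sC F=(n-2)\nabla^2F+(\Delta F)g$. Then
\be\label{conformal}
\Rc_{e^{-2F}g}=\Rc_g+\sC F+O(|\nabla F|^2).
\ee
Let $W$ be a compact suborbifold of codimension at least $2$, and let $r$ be the distance to $W$ in some smooth metric. Let $g_0$ be a smooth metric on a thin tube $T$ around $W$. A \emph{family of fillings} of $(T,g_0)$ consists of Riemannian orbifolds $(T_\ep,g_\ep)$, obtained from $T$ by replacing $\{r\leq C\ep\}$ with a compact piece, and positive functions $f_\ep$ on $T_\ep$, such that:
\begin{itemize}
\item $g_\ep\to g_0$ and $f_\ep\to r$ smoothly away from $W$ as $\ep\to0$;
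\item $|\nabla f_\ep|\leq C$ and $f_\ep\leq C(r+\ep)$, where $r=0$ on the new piece;
\item for all $\delta\in[0,1]$,
\be\label{filling}
\Rc_{g_\ep}+\delta\,\sC f_\ep\geq (c\delta/f_\ep-C)\,g_\ep .
\ee
\end{itemize}
The positive constants $c,C$ are independent of $\ep$ and $\delta$. The next lemma combines a logarithmic cutoff, in the manner of Gao \& Yau \cite{GaoYau}, with a conical conformal factor.

\begin{lem}[Gluing]\label{glue}
Let $g$ be a metric on $T$ with $\Rc_g>0$ which equals $g_0$ at the points of $W$. Then for small $\ep$, $T_\ep$ carries a metric with $\Rc>0$ which equals $g$ near the boundary of the tube.
\end{lem}

\begin{proof}
Let $\beta$ be a fixed cutoff function of $\log r/\log s$, equal to $1$ for $r\leq s^2$ and to $0$ for $r\geq s$. Put $g'=\beta g_0+(1-\beta)g$. Since $g-g_0=O(r)$, the metric $g'$ is bounded in $C^1$ uniformly in $s$, and
\[
|\Rc_{g'}|\leq C+\frac{C}{r|\log s|}.
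\]
Letting $\ep\to0$ in \eqref{filling} gives $\sC r\geq c/r-C$ for $g_0$, and hence for $g'$.

Let $\chi$ be a fixed cutoff supported in $T$ and equal to $1$ near $W$, and consider $e^{-2\delta\chi r}g'$. On $\{r\geq s\}$ its Ricci tensor is at least $\Rc_g-C\delta$, which is positive if we fix $\delta$ small. On $\{r\leq s\}$ it is at least $c\delta/r-C-C/(r|\log s|)$, which is positive if we then fix $s$ small.

On $\{r\leq s^2\}$ this metric is $e^{-2\delta r}g_0$, and we replace it with $e^{-2\delta f_\ep}g_\ep$. The latter has $\Rc>0$ by \eqref{filling} when $s$ and $\ep$ are small. On $\{s^2/2\leq r\leq s^2\}$ the two are as close as we like for small $\ep$, so we may interpolate there.
\end{proof}

We use the following fillings.

\textbf{(a) Bundles.} Let $Y$ be complete with $\Rc_Y\geq0$ and smoothly asymptotic to a flat cone. Let $v>0$ be a function on $Y$, smoothly asymptotic to the radius, with
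\be\label{vcond}
|\nabla v|\leq C,\qquad \Delta v\geq c/v,\qquad \nabla^2v\geq -C\Rc_Y .
\ee
Suppose that $T$ lies in a bundle of such cones over $W$, with a compact structure group which acts on $(Y,v)$, and that $g_0$ is a connection metric. Let $g_\ep$ be the connection metric on the associated bundle with fibre $\ep^2g_Y$, and let $f_\ep=\ep v$. The fibres are totally geodesic. The Killing fields of the structure group are bounded on the tube, together with their first derivatives. So O'Neill's formulas \cite[Chapter 9]{Besse} give $\Rc_{g_\ep}=\Rc_Y+O(1)$. Also $\nabla^2f_\ep$ is the fibrewise Hessian. Thus \eqref{filling} holds. It continues to hold if $g_\ep$ is multiplied by a factor whose logarithm is uniformly bounded in $C^2$.

\textbf{(b) Surgery on a short circle.} The Schwarzschild--Tangherlini metric \cite{Tang}
\[
(1-\varrho^{3-n})^{-1}d\varrho^2+(1-\varrho^{3-n})d\tau^2+\varrho^2g_{S^{n-2}},\qquad \varrho\geq1,\quad\tau\in\R/\tfrac{4\pi}{n-3}\Z,
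\]
is Ricci flat on $\R^2\times S^{n-2}$. Suitably rescaled, it fills the flat product $\R^{n-1}\times (S^1/\Z_k)$ along $0\times S^1$, with $\ep$ proportional to $1/k$. All estimates in Lemma \ref{glue} are local, so the dependence of the quotient on $k$ is harmless. We may also divide by a finite subgroup of $O(n-1)$.

For $v$ we take $\sqrt{1+\ell^2}$, where $\ell$ is the distance to $\{\varrho=1\}$. This satisfies \eqref{vcond}, because the level sets of $\ell$ are convex and have mean curvature at least $c/\ell$.

\textbf{A relative version.} In case (a), allow $W$ to have a boundary. Suppose that over a collar of $\partial W$ we have $g=g_0$, that $g_\ep=g_0$ there outside the new piece, and that $\Rc_{g_\ep}\geq c>0$ there. Then the metric in Lemma \ref{glue} can be taken equal to $g_\ep$ over any smaller collar. To see this, multiply $\delta$ in the proof by a cutoff function on $W$. Its derivatives cost $O(\delta)$. Over the collar, for $0\leq\delta'\leq\delta$,
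\[
\Rc_{g_\ep}+\delta'\sC f_\ep=(1-\delta')\Rc_{g_\ep}+\delta'(\Rc_{g_\ep}+\sC f_\ep)\geq c-C\delta .
\]

For related blow-ups of isolated singularities, see \cite{BM,Zhou}.

\begin{cor}[Blowing up]\label{blowup}
Suppose that $\Rc>0$ near a compact suborbifold $W$ with normal cone $\CC^l/\Z_k$, where $k\geq l$, and $\Z_k$ acts by scalars for an orthogonal complex structure defined up to sign. Replace each normal cone by the total space of $\sO(-k)\to\CC P^{l-1}$. Then the metric can be changed in an arbitrarily thin tube so that it is smooth on the new orbifold and has $\Rc>0$ in the tube.
\end{cor}

\begin{proof}
Use the normal exponential map and (a), with $v=\sqrt{1+\ell^2}$ and $\ell$ the distance to the zero section. For $l=1$ let $Y$ be a rotationally symmetric rounded cone. For $l\geq2$ let $Y$ carry Calabi's Ricci flat metric \cite{Calabi}
\[
(1-\varrho^{-2l})^{-1}d\varrho^2+\varrho^2(1-\varrho^{-2l})\theta^2+\varrho^2g_{FS},\qquad\varrho\geq1,
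\]
with the Hopf circle divided by $\Z_k$. In both cases \eqref{vcond} holds for the same reason as in (b).

For $l\geq2$ this leaves a cone angle $2\pi l/k\leq2\pi$ along the exceptional divisor. Near the divisor, the glued metric is obtained from a smooth rotation-invariant metric by changing the period of the angle. So the local estimates of Lemma \ref{glue} are unchanged, and the argument for $l=1$ removes the cone angle.
\end{proof}

\section{Moving Ricci curvature by surgery}\label{secholes}

Suppose that a circle acts freely and isometrically on a manifold $M$, with quotient $B$. Write $g=g_B+A^2\theta^2$, and let $\xi$ be the unit vertical vector, or its dual. For horizontal $V$,
\be\label{KK}
\begin{gathered}
\Rc(V,V)=\Rc_B(V,V)-\frac{\nabla^2A(V,V)}{A}-\frac{A^2}{2}|\iota_Vd\theta|^2,\\
\Rc(\xi,\xi)=-\frac{\Delta A}{A}+\frac{A^2}{4}|d\theta|^2,\qquad
\Rc(\xi,V)=\frac{1}{2A^2}\,d^*(A^3d\theta)(V).
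\end{gathered}
\ee
In orthonormal frames, $A\Rc$ is therefore a smooth function of the $2$-jets of $g_B$, $\theta$ and $A$, even where $A=0$.

\begin{lem}[Closing a boundary]\label{close}
Suppose that $\Rc_g>0$ and that $B$ has compact, strictly convex boundary. For all large $k$, the manifold obtained from $M/\Z_k$ by collapsing the circles over $\partial B$ has an invariant metric with $\Rc>0$, equal to $g$ outside a thin collar.
\end{lem}

\begin{proof}
In a collar write $g_B=dx^2+\gamma_x$, so that $\II=-\frac12\partial_x\gamma_x>0$. Choose a gauge in which $\theta=\theta_x$ has no $dx$ component. Put $a=2\max A$, the maximum being over the collar, and $\ep=a/k$. Fix $b>0$ with $ab<\min A$. Let $\sigma_0>0$ be smooth, even and convex, with $\sigma_0''(0)>0$ and $\sigma_0(x)=|x|$ for $|x|\geq b$. On $\{x\leq\ep\}$ consider
\[
dx^2+\gamma_{\sigma(x)}+A_1^2\,\theta_{\sigma(x)}^2,\qquad \sigma=\ep\sigma_0(x/\ep),\quad A_1=a\sin(x/\ep).
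\]
This closes up smoothly on the quotient by $\Z_k$. By \eqref{KK}, its Ricci curvatures in the directions $\partial_x$ and $\xi$ are $\ep^{-2}+O(\ep^{-1})$. The remaining diagonal block is
\[
(\sigma''+\sigma'A_1'/A_1)\,\II+O(1)\geq c/\ep,
\]
and the off-diagonal blocks are $O(\ep^{-1})$. So $\Rc>0$ for small $\ep$.

We have $A_1<A$ for $x\leq b\ep$, and $A_1>A$ at $x=\ep$. Where $A_1$ and $A$ are close, the new and old metrics thus have the same base and the same connection. Join them by a regularized minimum of $A_1$ and $A$. Its gradient is a convex combination of the two gradients. Its Hessian is the same combination of the two Hessians, minus a nonnegative form. By \eqref{KK}, the Ricci tensor is at least a convex combination of the two Ricci tensors, up to an error which vanishes with the regularization parameter.
\end{proof}

Given a submersion $\pi:B\to\R^3$, let $\Pi$ denote the restriction of $g$ to the span of the gradients of the components of $\pi$, extended by zero on the orthogonal complement. Thus $g=\Pi+\xi\otimes\xi+g_T$, where $g_T$ has rank $n-4$.

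\begin{prop}\label{holes}
Let $\pi:B\to\R^3$ be a submersion which is proper onto its image, and let $\mu\geq0$ be a smooth compactly supported function on $B$. Suppose that
\be\label{admissible}
\Rc_g+\mu\,(\xi\otimes\xi-\Pi)>0.
\ee
Then for all large $k$ one can modify $M/\Z_k$ inside a compact set to obtain a smooth manifold with $\Rc>0$. The circle $S^1/\Z_k$ acts on it isometrically, and freely outside a fixed set of codimension two.
\end{prop}

\begin{proof}
We place a small Schwarzschild metric along each of many fibres of $\pi$.

\textbf{Step 1 (The metric).} Let $\chi$ be a compactly supported cutoff on $\pi(B)$ which equals $1$ on $\pi(\operatorname{supp}\mu)$. Let $\mu_1$ be $\mu$ plus a small positive constant. We may replace $\mu$ by $(\chi\circ\pi)\mu_1$ without losing \eqref{admissible}. For $p\in B$ let $G_p$ be the inner product on $\R^3$ which corresponds to $\Pi$ under $d\pi$, and let $J(p)\,dy$ be its volume form.

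Fix a small $\eta>0$; we will then let $s\to0$. Let $y_i$ run through the points of the lattice $\eta s\Z^3$ at which $\chi\geq\eta$. Let $\beta$ be a cutoff on $[0,1)$ equal to $1$ near $0$. Define functions on $B$ by
\[
r_i=|\pi-y_i|_{G},\qquad m_i=\frac{(\eta s)^3}{4\pi}\chi(y_i)\,\mu_1J,\qquad V_i=\frac{m_i}{r_i}\,\beta(r_i/s).
\]
We work over a fixed compact neighbourhood of $\operatorname{supp}\chi$, and set $V_i=0$ elsewhere. There $m_i$ is comparable to $s^3$, and $\log m_i$ has bounded derivatives. A bounded number of the $V_i$ are nonzero at any point. On the set where all $V_i<2$, put
\[
\hat g=g_T+\prod_i\Big(1+\frac{V_i}2\Big)^4\,\Pi+\prod_i\Big(\frac{1-V_i/2}{1+V_i/2}\Big)^2\xi\otimes\xi .
\]
With one index, constant coefficients and $\beta=1$, this is the product of $\R^{n-4}$ with the $4$-dimensional Schwarzschild metric in isotropic coordinates. We call that product the \emph{model}. Write the Schwarzschild metric of unit mass as
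\[
d\ell^2+a(\ell)^2d\tau^2+b(\ell)^2g_{S^2},\qquad \ell\geq0.
\]
Regard $\ell$ as a function of the isotropic radius $r_i/m_i\geq\frac12$. Then $r_i$ is comparable to $m_i(1+\ell)$, and $a$ to $\ell/(1+\ell)$.

Fix $\eta'>0$ so small that the tubes $\{r_i\leq4\eta's\}$ are disjoint and $\beta(r_i/s)=1$ on them. Let $T_i=\{r_i\leq\eta's\}$.

\textbf{Step 2 (Curvature).} We claim that there is $c_0>0$ such that, for small $s$,
\be\label{prehole}
\Rc_{\hat g}\geq c_0\ \text{ off }\ \bigcup_iT_i,\qquad
\Rc_{\hat g}\geq c_0-\frac{C}{m_i\,\ell(1+\ell)}\ \text{ on }\ T_i .
\ee
Off the tubes, the $j$th derivatives of the $V_i$ are $O(s^{2-j})$. So, up to $O(s)$, the change in $\Rc$ is given by the flat linearization with all coefficients frozen. If $V$ is a function on $\R^3$, the variation $2V(\Pi-\xi\otimes\xi)$ of the flat metric changes $\Rc$ by $(\Delta V)(\xi\otimes\xi-\Pi)$. On $\R^3\setminus0$ we have $\Delta(\beta(r)/r)=4\pi\varphi(r)$, where $\varphi$ is smooth, compactly supported and of integral $1$. Hence the coefficient of $\xi\otimes\xi-\Pi$ is the Riemann sum
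\[
\mu_1\sum_i\chi(y_i)\,s^{-3}\varphi(r_i/s)\,J\,(\eta s)^3=\mu+O(\eta)+o(1).
\]
The constant in $O(\eta)$ does not depend on $\eta$. For small $\eta$, \eqref{admissible} now gives the first inequality.

On $T_i$, let $g'$ be $\hat g$ with the $i$th factors omitted. It is bounded in $C^2$. Since $\varphi(r_i/s)=0$ on $T_i$, the same computation gives $\Rc_{g'}\geq c_0$. Consider a point with $r_i=r$, and let $m$ be the value of $m_i$ at the nearest point of $\pi^{-1}(y_i)$. Take $x=(m/m_i)G^{1/2}(\pi-y_i)$ as three of the coordinates, so that $V_i=m/|x|$ exactly, and dilate lengths by $1/r$. On a ball of bounded radius, the three summands of $g'$ then differ from constant ones by $O(r)$ in $C^2$, and $A\,d\theta$ is $O(r)$ in $C^1$.

Compare $\Rc_{\hat g}$ and $\Rc_{g'}$ in corresponding orthonormal frames. By \eqref{KK}, their difference multiplied by $a(\ell)$ is a smooth function of $m/r$ and of these $O(r)$ deviations. It vanishes when $m/r=0$. It also vanishes when the deviations do, since the model is Ricci flat. So it is $O(r\cdot m/r)$. Scaling back, the difference is $O(m/(r^2a))$, which proves \eqref{prehole}.

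\textbf{Step 3 (Correction).} Let $H=a'/a+2b'/b$. Both summands are positive, $\ell H\to1$ as $\ell\to0$, and $\ell H\to2$ as $\ell\to\infty$. Fix $\ell_0$ with $H\geq1.9/(\ell+\ell_0)$, and define $v$ by
\[
v(0)=0,\qquad v'=(1+\ell/\ell_0)^{-3/5}.
\]
On the Schwarzschild metric, $\Delta v$ and all eigenvalues of $2\nabla^2v+(\Delta v)g$ are at least
\[
3v''+Hv'=\Big(H-\frac{1.8}{\ell+\ell_0}\Big)v'\geq\frac{Hv'}{19},
\]
while $|\nabla^2v|\leq CHv'$.

On $T_i$ put $F=\Lambda m_iv(\ell)$, with $\Lambda$ a large constant. Multiply the $\Pi$ and $\xi$ parts of $\hat g$ by $e^{-2F}$, and $g_T$ by $e^{-2\sigma F}$. On the model, the first variation of $\Rc$ is
\[
\big(2+(n-4)\sigma\big)\nabla^2F+(\Delta F)g\ \text{ on the Schwarzschild factor},\qquad \sigma(\Delta F)g\ \text{ on }\R^{n-4}.
\]
For a small fixed $\sigma>0$ this is at least $c\Lambda v'/(m_i\ell)$. The nonlinear terms, and the deviations from the model described in Step 2, change this gain by a relative error $o(1)$; here we use $v\leq C\ell v'$. Since $v'\geq c/(1+\ell)$, a large fixed $\Lambda$ makes the gain more than twice the error in \eqref{prehole}.

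We cut $F$ off on the outer half of $T_i$. There $F=O(m_i^{3/5}s^{2/5})=O(s^{11/5})$, so the cutoff changes $\Rc$ by $O(s^{1/5})$. The error in \eqref{prehole} is $O(s)$ there. Both are absorbed by $c_0$.

\textbf{Step 4 (Closing up).} Fix $s$ small. We have a metric with $\Rc>0$ whose base metric and connection are smooth up to the compact boundary $\bigcup_i\{V_i=2\}$. Its function $A$ vanishes to first order on that boundary, and by Step 3, $A\Rc$ is positive definite there. By \eqref{KK} the tangential part of $A\Rc$ on the boundary is $-\nabla^2A=|\nabla A|\,\II$. So the boundary is strictly convex. Positivity of $A\Rc$ is an open condition, so we may add to $A$ a small cutoff function which is positive on the boundary. Lemma \ref{close} completes the proof.
\end{proof}

\section{Shrinking a cap}\label{secshrink}

Let $(N,g_N)$ be a cap of dimension $d$, and let $\kappa$ be the least eigenvalue of $\Rc_N$. We first extend $r^2/2$ over the core.

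\begin{lem}\label{potential}
There is a smooth function $u$ on $N$, equal to $r^2/2$ outside the core, such that
\[
S=\nabla^2u-g_N,\qquad P=\tr S,\qquad w=|\nabla u|^2-2u
\]
satisfy $P>0$ on the core, $|S|+|w|\leq CP$, and $P+|\Rm|\leq C\kappa$.

If $d\geq4$ and $U'$ is a neighbourhood of a free circle orbit in the smooth part of the core, there is also a smooth $f\geq0$, vanishing outside the core, with
\[
f+|\nabla f|\leq CP,\qquad|\nabla^2f|\leq C\kappa,\qquad \Delta f\geq3P+\kappa\ \text{ off }U'.
\]
\end{lem}

\begin{proof}
Write the end as $ds^2+h(s)^2g_{S^{d-1}}$, where $h=re^{-F}$ and $h'=1-rF'(r)$. Put $f_0=\int_s^\infty(h'-1)$. As $r\uparrow R$ we have $0<f_0\ll h'-1\ll-h''$. Hence $\kappa$ and $|\Rm|$ are both comparable to $-h''$.

Near and outside $\{r=R\}$ define $u$ by $u'=h$. Then $S=(h'-1)g_N$ and $w'=2h(h'-1)$, so all the bounds hold there. By compactness, it remains to extend $u$ inwards with $\Delta u>d$.

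We use Payne's gradient estimate \cite{Payne}. Let $\Omega$ be the compact region bounded by a level set of $r$ just inside the core. Its boundary has mean curvature $H=(d-1)h'/h$. Choose a constant $a$ with $1<a<h'$, and solve $\Delta v=ad$ in $\Omega$ with $v=u$ on $\partial\Omega$. By Bochner's formula, $|\nabla v|^2-2av$ is subharmonic. So it attains its maximum at a boundary point where the outward derivative $v_\nu>0$ is largest, and there $v_{\nu\nu}\geq a$. Since $v_{\nu\nu}=ad-Hv_\nu$, we get $v_\nu\leq ah/h'<u_\nu$ on all of $\partial\Omega$. A regularized maximum of $u$ and $v$ near $\partial\Omega$ is the required extension.

The function $f_0$ has the stated upper bounds near $\{r=R\}$, and $\Delta f_0\geq c\kappa$ there. Remove from $\Omega$ a thin tube around the given orbit. On the rest, which is connected, solve $\Delta f_1=1$, with $f_1=f_0$ on $\partial\Omega$ and $f_1$ a large constant on the boundary of the tube. By Hopf's lemma, $f_1>0$ and $\partial_\nu f_1<\partial_\nu f_0$ on $\partial\Omega$. Join $f_0$ and $f_1$ as before, extend positively over the tube, and multiply by a large constant.
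\end{proof}

\begin{proof}[Proof of Corollary \ref{spaceforms}]
For (i), truncate $M$ and rescale. The manifold $M$ is a cap, so Lemma \ref{potential} applies to it. For $\sigma=\pm1$ consider
\[
g_\sigma=(1+\sigma\ep^2u/2)^{-2}\ep^2g\quad\text{on }\{\ep^2u<2\}.
\]
Outside the core this is the conformal model of the hemisphere or of $\mathbb H^n$, modulo $\Gamma$. On the core, the conformal change formula and $|S|+|w|\leq C\kappa$ give
\[
\Rc_{g_\sigma}-(n-1)\sigma g_\sigma=\Rc_g+O(\ep^2\kappa)\,g .
\]
This is positive for small $\ep$.
\end{proof}

Given a positive function $\lambda(\rho)$, define on $N\times\R$
\[
\gamma=\lambda^2g_N+2\,d\lambda\;d(\lambda u)+d\rho^2,\qquad Q=\lambda^2u+\rho^2/2,\qquad D=1-\lambda'^2w .
\]
Products of $1$-forms are symmetric products. If $x$ is the cone coordinate outside the core and $z=\lambda x$, then there $\gamma=|dz|^2+d\rho^2$ and $Q=(|z|^2+\rho^2)/2$. So $\gamma$ is exactly flat outside the core, whatever $\lambda$ is. Completing the square shows that $\gamma$ is a metric when $D>0$, with
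\be\label{inverse}
\gamma^{-1}=\lambda^{-2}g_N^{-1}+D^{-1}\big(\partial_\rho-\tfrac{\lambda'}{\lambda}\nabla u\big)^2 .
\ee

\begin{lem}\label{formulas}
For any function $f$ on $N$, the Hessians with respect to $\gamma$ are
\begin{align*}
\nabla^2\rho&=\tfrac{\lambda'}{D}\,(w\lambda''d\rho^2-\lambda S),\\
\nabla^2f&=\nabla_N^2f-2\tfrac{\lambda'}{\lambda}\,df\,d\rho+\tfrac{\langle\nabla f,\nabla u\rangle_N}{D}\big(\lambda'^2S-\tfrac{\lambda''}{\lambda}d\rho^2\big),\\
\nabla^2Q&=\gamma+\tfrac{\lambda-\rho\lambda'}{D}\,(\lambda S-w\lambda''d\rho^2).
\end{align*}
Moreover $|\nabla Q|^2=2Q+w(\lambda-\rho\lambda')^2/D$, and
\[
\Rm_\gamma=\lambda^2\Rm_N+\tfrac{2\lambda\lambda''}{D}\,d\rho^2\wedge S-\tfrac{\lambda^2\lambda'^2}{D}\,S\wedge S .
\]
Here $\wedge$ is the Kulkarni--Nomizu product, normalized so that $g\wedge g$ has sectional curvature $1$.
\end{lem}

\begin{proof}
We use a Lorentzian metric resembling the ambient metric of Fefferman \& Graham \cite{FG}:
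\[
\hat\gamma=\tau^2g_N+2\,d\tau\,dv+d\rho^2 .
\]
It is a warped product over a flat base, and the warping function $\tau$ is linear with null gradient. So its curvature is $\tau^2\Rm_N$, and
\[
\hat\nabla^2\tau=\hat\nabla^2\rho=0,\qquad\hat\nabla^2v=\tau g_N,\qquad\hat\nabla^2f=\nabla_N^2f-2\,df\,d\tau/\tau .
\]
In particular $\hat Q=\tau v+\rho^2/2$ has Hessian $\hat\gamma$, and $|d\hat Q|^2=2\hat Q$.

The metric $\gamma$ is induced on $\{c_1=c_2=0\}$, where $c_1=\tau-\lambda(\rho)$ and $c_2=v-\tau u$, and $\hat Q$ restricts to $Q$. Along this submanifold $\hat\nabla^2c_1=-\lambda''d\rho^2$ and $\hat\nabla^2c_2=-\lambda S$. The Gram matrix of $dc_1,dc_2$ and its inverse are
\[
\begin{pmatrix}\lambda'^2&1\\1&w\end{pmatrix},\qquad (I^{ab})=\frac1D\begin{pmatrix}-w&1\\1&-\lambda'^2\end{pmatrix}.
\]
The Gauss equation reads $\Rm_\gamma=\widehat{\Rm}+I^{ab}\,\hat\nabla^2c_a\wedge\hat\nabla^2c_b$. The Hessian of the restriction of a function $F$ is $\hat\nabla^2F-I^{ab}\langle dF,dc_a\rangle\hat\nabla^2c_b$. For $F=\rho$, $f$ and $\hat Q$, the pairs $(\langle dF,dc_1\rangle,\langle dF,dc_2\rangle)$ are
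\[
(-\lambda',0),\qquad(0,-\langle\nabla f,\nabla u\rangle_N/\lambda),\qquad(\lambda-\rho\lambda',0).
\]
Substituting these gives all of the formulas.
\end{proof}

Now suppose that $N$ has an effective isometric circle action with generator $X_N$. We add an angle $\phi$, and consider
\be\label{arm}
g=\gamma+A^2d\phi^2,\qquad A=\rho+\lambda'f,\qquad \xi=X/|X|,\quad X=X_N+\omega\partial_\phi,
\ee
where $\omega>0$ is a constant. There are two cases.

If $d=2$, we take $f=0$ and $\Pi=g-\xi\otimes\xi$.

If $d\geq4$, we fix a tube $U$ around a free orbit, with closure in the smooth part of the core where the action is free. We choose invariant coordinates $x^1,\dots,x^{d-1}$ which identify its orbit space with an open cube. We fix a smaller tube $U'\Subset U$, and a cutoff $\psi$ supported in $U$ and equal to $1$ on $U'$. We take $f$ from Lemma \ref{potential}, and over $U$ we let $\Pi$ be defined by $(x^1,x^2,x^3)$.

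\begin{prop}\label{shrink}
There are $\rho_1,c_1,C>0$, depending only on the choices above, such that the following holds. Suppose that $\lambda:[\rho_1,\infty)\to(0,1]$ satisfies, for some $c\leq c_1$,
\be\label{lambda}
0\leq-\lambda'\leq\frac c\rho,\qquad0\leq\lambda''\leq\frac{c}{\rho^2},\qquad\lambda'''\leq0,\qquad\lambda'^2\leq c\lambda,\qquad\lambda''+\frac{\lambda'}\rho\geq\frac{\lambda''}{3\rho}.
\ee
Put $e=P|\lambda'|/(\lambda\rho)$, and
\[
\mu=\frac{P}{2\lambda}\Big(\lambda''-\frac{\lambda'}{\rho}\Big)\ \text{ if }d=2,\qquad \mu=\frac{\Lambda\psi|\lambda'|}{\lambda^2\rho}\ \text{ if }d\geq4,
\]
where $\Lambda$ is a suitable constant. Then the metric \eqref{arm} satisfies
\[
\Rc_g+\mu(\xi\otimes\xi-\Pi)\geq\frac{e}{10\rho}\,g,\qquad|\nabla^2Q|\leq C(1+\rho^2e),\qquad\big||\nabla Q|^2-2Q\big|\leq C .
\]
\end{prop}

No constant here depends on a lower bound for $\lambda$.

\begin{proof}
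Outside the core $g$ is flat, $\mu=e=0$ and $\nabla^2Q=g$. So we work on the core. Put $E=P\lambda''/\lambda$, so that $e\leq E\leq Cc\,\kappa/\lambda^2$. Write a tangent vector as $V=V_N+a\,\partial_\rho+b\,A^{-1}\partial_\phi$, and measure $V_N$ with $g_N$. Then
\be\label{norms}
\begin{split}
g(V,V)&\leq2\lambda^2|V_N|^2+(1+C\lambda'^2)a^2+b^2,\\
\xi(V)^2&\geq(1-C\rho^{-2})b^2-C\lambda^2|V_N|^2 .
\end{split}
\ee
The second line follows from $g(V,X)=\lambda^2\langle V_N,X_N\rangle_N+\omega Ab$.

Contracting $\Rm_\gamma$ with \eqref{inverse} and using Lemma \ref{potential} gives
\[
\Rc_\gamma(V,V)=\Rc_N(V_N,V_N)+O(c\kappa)|V_N|^2+\big(1+O(\lambda'^2)\big)Ea^2+O(P|\lambda'|\lambda'')|V_N||a| .
\]
To obtain $\Rc_g$ on the base we subtract $\nabla^2A/A$, where
\be\label{hessA}
\nabla^2A=(1+\lambda''f)\nabla^2\rho+\lambda'''f\,d\rho^2+2\lambda''\,df\,d\rho+\lambda'\nabla^2f .
\ee
The term containing $\lambda'''$ has a favourable sign. By Lemma \ref{formulas}, the others contribute
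\[
O(c\kappa)|V_N|^2+O(|\lambda'|/\rho)Ea^2+O\Big(P\lambda''+\frac{P\lambda'^2}{\lambda\rho}\Big)|V_N||a| .
\]
By Cauchy--Schwarz and $P\leq C\kappa$, the mixed terms are at most $\frac\kappa4|V_N|^2$ plus
\[
CP\Big(\lambda''^2+\frac{\lambda'^4}{\lambda^2\rho^2}\Big)a^2\leq C\lambda''\Big(\lambda+\frac{\lambda'^2}{\lambda}\Big)Ea^2 ,
\]
where we used $|\lambda'|/\rho\leq\lambda''$. Therefore, for small $c$,
\be\label{base}
\Rc_g(V,V)\geq\frac\kappa2|V_N|^2+\Big(1-\frac{Cc}{\rho}\Big)Ea^2-\frac{\Delta_\gamma A}{A}\,b^2 .
\ee
Lemma \ref{formulas} and \eqref{inverse} also give
\[
\Delta_\gamma\rho=\rho e\,\big(1+O(c/\rho^2)\big),\qquad\langle\nabla\rho,\nabla f\rangle_\gamma=O(\rho e),\qquad\Delta_\gamma f=\lambda^{-2}\big(\Delta_Nf+O(c\kappa)\big).
\]

Suppose that $d=2$. Then $\mu=(E+e)/2\leq E$ and $\xi\otimes\xi-\Pi=2\xi\otimes\xi-g$. From \eqref{norms} and \eqref{base},
\[
\big(\Rc_g+\mu(\xi\otimes\xi-\Pi)\big)(V,V)\geq\frac\kappa4|V_N|^2+\Big(E-\mu-\frac{CcE}\rho\Big)a^2+\Big(\mu-e-\frac{CE}{\rho^2}\Big)b^2 .
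\]
The last condition in \eqref{lambda} says that $E-\mu=\mu-e\geq E/(6\rho)$. The desired inequality follows for $c$ small and $\rho_1$ large.

Suppose that $d\geq4$. The trace of \eqref{hessA} gives
\[
-\Delta_\gamma A\geq|\lambda'|\lambda^{-2}(\Delta_Nf-Cc\kappa-2P).
\]
So $-\Delta_\gamma A/A\geq e$ off $U'$, and $-\Delta_\gamma A/A\geq e-C|\lambda'|/(\lambda^2\rho)$ on $U'$. The form $\Pi$ is built from $dx^1,dx^2,dx^3$, so $\Pi(V,V)\leq\lambda^2|V_N|^2$ by \eqref{inverse}. Hence
\[
\mu(\xi\otimes\xi-\Pi)(V,V)\geq\tfrac12\mu b^2-C\Lambda c\,\psi|V_N|^2 .
\]
Choose $\Lambda$ so that the first term covers the deficit on $U'$. As $\kappa$ is bounded below on $U$, the second term is absorbed by \eqref{base} when $c$ is small.

The bounds on $|\nabla Q|^2$, and on $\nabla^2Q$ along the base, are read off from Lemma \ref{formulas}. The remaining entry of $\nabla^2Q$ is $\langle\nabla A,\nabla Q\rangle/A$. It obeys the same bound, because \eqref{inverse} gives $\langle\nabla\rho,\nabla Q\rangle=\rho+O(1)$ and $\langle\nabla f,\nabla Q\rangle=O(1+\rho^2e)$.
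\end{proof}

\section{Proof of Theorem \ref{main2}}\label{secproof}

We treat the case $m=2$ and the inductive step together. Both start from a product $N\times N'$, with the product metric $g_0$ and the diagonal circle action.

In the \emph{initial case}, $N$ and $N'$ are smooth rotationally symmetric $2$-dimensional caps, obtained by rounding the cones $\CC/\Z_2$ and $\CC/\Z_3$. The product of these cones is $\CC^2/\Z_6$, and the action is that of $S^1/\Z_6$ with weights $(3,2)$.

In the \emph{inductive case}, $N$ is the cap given by the theorem in dimension $d=2m\geq4$, and $N'=\CC$. The product of the cones is $\CC^{m+1}/\Z_{q_m}$, and the action is that of $S^1/\Z_{q_m}$ with weights $(3,2,q_2,\dots,q_m)$.

Outside a compact set, the curvature of $g_0$ is confined to \emph{arms}. An arm is the product of the closed core of one factor with the flat region $\{\rho\geq\rho_1\}$ of the other. There are two arms in the initial case, which we treat identically, and one in the inductive case. We use the notation of section \ref{secshrink} for each arm, and call a pair $(g,\mu)$ \emph{admissible} where \eqref{admissible} holds. Let
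\[
\zeta(s)=\exp\big(-3s/(1-s)\big)\ \text{ for }0\leq s<1,\qquad\zeta(s)=0\ \text{ for }s\geq1.
\]
This function is smooth, and $\zeta'<0<\zeta''$ on $[0,1)$.

\begin{proof}[Proof of Theorem \ref{main2}]
\textbf{Step 1 (Positivity on a compact set).} Let $Q$ be the sum of the functions $u$ of the two factors, with $u=\rho^2/2$ on $\CC$. Fix $Q_0\geq1$ with $Q+Q_0\geq1$, and put $\Phi=(Q+Q_0)^{-p}$. The Hessian of $Q$ is bounded, and $|\nabla Q|^2=2Q+O(1)$. So $\sC\Phi>0$ outside any given neighbourhood of the critical set of $Q$, once $p$ is large. This way of spreading positive Ricci curvature goes back to Ehrlich \cite{Ehrlich}.

We claim that for large $p$ there are a compactly supported tensor $h$ and a compactly supported function $\mu_0\geq0$ such that
\be\label{seed}
\big(e^{-2t\Phi}(g_0+th),\;t\mu_0\big)
\ee
is admissible on any given compact set, for all small $t>0$. Let $T$ be the derivative of the Ricci tensor of \eqref{seed} at $t=0$. Since $\Rc_{g_0}\geq0$, it suffices that $T+\mu_0(\xi\otimes\xi-\Pi)$ be positive on the kernel of $\Rc_{g_0}$ at each point.

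In the initial case the critical set of $Q$ lies in the product of the cores, where this kernel is zero. So we take $h=0$ and $\mu_0=0$.

In the inductive case $h$ and $\mu_0$ will vanish outside $N^\circ\times\CC$, so $T=\sC\Phi>0$ there. On $N^\circ\times\CC$ the kernel is the tangent plane of $\CC$. On that plane, a variation $h=2\alpha g_N+2\beta g_\CC$ gives
\be\label{variation}
T=\sC\Phi-d\,\nabla_\CC^2\alpha-(\Delta_N\beta+\Delta_\CC\beta)\,g_\CC .
\ee
Let $\chi=\zeta(\rho^2/b^2)$, so that $\Delta\chi\geq-C\chi/b^2$. For a large fixed $b$, Lemma \ref{potential} gives $\Delta(f\chi)\geq P\chi$ off $U'\times\CC$. The critical set of $Q$ is a compact subset of $N^\circ\times\{0\}$. So for large $p$, and then large $\Lambda_1$, the form
\[
T_1=\sC\Phi+\Lambda_1\Delta(f\chi)\,g_\CC
\]
is positive on the tangent plane of $\CC$ outside $U'\times\{\rho<b\}$.

Let $v(\rho)=\zeta(\rho/2b)$. As $v''>0$ on $[0,b]$, we can fix $\Lambda_2$ such that $T_1(\partial_\rho,\partial_\rho)+\Lambda_2\psi v''>0$ everywhere. The function $v$ has a corner at the origin of $\CC$, which we smooth as follows. Put $\sigma=\sqrt{\rho^2+\delta^2}$, and note that $\Delta_\CC\log(\delta+\sigma)=\delta/\sigma^3$. Let $\chi_1$ be a cutoff on $\{\rho<b\}$ equal to $1$ near $0$, and define $h$ by
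\[
\alpha=-\frac{\Lambda_2}{d}\,\psi\,v(\sigma),\qquad
\beta=-\Lambda_1f\chi-\Lambda_2\Lambda_3\,\psi\,\chi_1\,\delta\log(\delta+\sigma).
\]
Here $\Lambda_3$ is a constant with $\Lambda_3+v'(s)\geq sv''(s)$ for all $s$. By \eqref{variation}, uniformly as $\delta\to0$,
\[
(T-T_1)(\partial_\rho,\partial_\rho)=\Lambda_2\psi\Big(v''(\sigma)\frac{\rho^2}{\sigma^2}+\big(\Lambda_3+v'(\sigma)\big)\frac{\delta^2}{\sigma^3}\Big)+o(1)\geq\Lambda_2\psi v''(\rho)-o(1).
\]
On the tangent plane of $\CC$ we have $T=T_1$ outside $\operatorname{supp}\psi\times\{\rho\leq2b\}$. So $T(\partial_\rho,\partial_\rho)>0$ everywhere for small $\delta$.

All the variations are invariant under $O(2)$ acting on $\CC$. Hence $T$ is diagonal in $\partial_\rho,\partial_\phi$, and is a multiple of $g_\CC$ at $\rho=0$. So positivity can fail only in the direction $\partial_\phi$, and only on a compact subset of $U\times(\CC\setminus0)$. There $\Pi$ vanishes on the tangent plane of $\CC$, while $\xi(\partial_\rho)=0$ and $\xi(\partial_\phi)\neq0$. A large $\mu_0$, compactly supported in $U\times\{0<\rho<3b\}$, proves the claim.

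\textbf{Step 2 (Shrinking the arms).} Increase $\rho_1$ so that the arms are disjoint from each other and from the supports of $h$ and $\mu_0$. Let $\sK$ be the compact set obtained from the support of $\Rm_{g_0}$ by deleting the part $\rho>\rho_1+1$ of each arm.

For large $L$ and $\ep\in(0,\frac12]$ define
\[
\lambda(\rho)=1-c\int_1^\rho\Big(\frac1s+\frac1{s^2}\Big)\zeta(s/L)\,ds,
\]
with $c$ chosen so that $\lambda=\ep$ for $\rho\geq L$. The integral diverges as $L\to\infty$, so $c\to0$ uniformly in $\ep$.

The conditions \eqref{lambda} hold with $Cc$ in place of $c$. The first two are immediate. The third holds because $-\lambda'$ is a product of nonnegative, nonincreasing convex functions. The fourth follows from $\lambda'^2=-2\int_\rho^\infty\lambda'\lambda''$. For the fifth, we have $\lambda''+\lambda'/\rho\geq|\lambda'|/(2\rho^2)$, and so $\lambda''\leq(1+2\rho)(\lambda''+\lambda'/\rho)$.

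Interpolate between $1$ and $\lambda$ on $[\rho_1,\rho_1+1]$ with a fixed cutoff, and use the metric \eqref{arm} on each arm. In the coordinate $z=\lambda x$ the surrounding region is still flat. Let $g$ be the resulting metric, including the term $th$, and extend $Q$ as in section \ref{secshrink}. Let $\mu$ be $t\mu_0$ plus the density from Proposition \ref{shrink} multiplied by the same cutoff. Finally put
\[
\tilde g=e^{-2t\Phi_L(Q)}g,\qquad\Phi_L(Q)=(Q+Q_0)^{-p}\,\zeta(Q/8L^2).
\]
We claim that $(\tilde g,\mu)$ is admissible on $\{Q<8L^2\}$ for all $\ep$, if we choose $p$ large, then $t$ small, and then $L$ large.

Uniformly in $L$,
\[
\Phi_L''\geq\frac{p\,|\Phi_L'|}{Q+Q_0},\qquad|\Phi_L'|\leq C_p(Q+Q_0)^{-p-1}.
\]
Outside $\sK$, $|\nabla Q|^2$ is comparable to $Q+Q_0$. So \eqref{conformal} and Proposition \ref{shrink} give there, for small $t$,
\be\label{outer}
\Rc_{\tilde g}+\mu(\xi\otimes\xi-\Pi)\geq\Big(\frac{e}{10\rho}+t|\Phi_L'|\Big(\frac pC-C-C\rho^2e\Big)\Big)g\geq t|\Phi_L'|\,g .
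\ee
The terms containing $e$ are absent off the arms. For the last inequality we take $p\geq C(C+1)$, and then $t$ so small that $10Ct\rho^3|\Phi_L'|\leq1$. The conformal change multiplies $\xi\otimes\xi-\Pi$ by a positive function, which we absorb into $\mu$.

We also fix $t$ so small that \eqref{seed} is admissible on $\sK$. As $L\to\infty$, the pair $(\tilde g,\mu)$ converges smoothly to \eqref{seed} on $\sK$, uniformly in $\ep$. This proves the claim. Now fix $L$, so that only $\ep$ remains free.

\textbf{Step 3 (Ending the arms).} For $\rho\geq L$ we have $\mu=0$, and near an arm $\tilde g$ is conformal to the product of $\ep^2g_N$ with a flat surface. Let $g^*$ be the metric obtained by replacing $\ep^2g_N$ with its asymptotic cone. It does not depend on $\ep$. By \eqref{outer}, both metrics have Ricci curvature bounded below by a positive constant, independent of $\ep$, on $\{L\leq\rho\leq3L,\ |z|\leq1\}$.

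Consider the orbit $W=\{z=0,\ \rho=2L\}$ in $g^*$. Let $\tau=\phi/\omega$, and let $y$ be obtained from $z$ by flowing along $X_N$ for time $-\tau$. In the coordinates $(y,\rho,\tau)$ we have $X=\partial_\tau$, and along $W$ the metric $g^*$ agrees with a flat product. We divide the whole space by a large cyclic subgroup $\Z_{k'}$ of the circle, and apply Lemma \ref{glue} to $g^*$ near $W$ with the filling (b). This keeps $\Rc>0$, and creates a component $S^d/G$ of the fixed set.

The surgery cuts the axis $\{z=0\}$ in two. The part which starts at $\rho=L$ becomes a compact disc $W'$, on which the circle acts by rotation. The coordinate $y$ trivializes the normal bundle of $W'$ conformally, since all metrics used in the surgery are $U(d/2)$-invariant at points of the axis. We can therefore identify a tube around $W'$ equivariantly with an open subset of $(\text{cone})\times W'$, so that $g^*$ agrees along $W'$ with a conformal multiple of a connection metric. Over the collar $L\leq\rho\leq L+2$ we take the connection form $X_N\,d\tau$ and the factor $e^{-2t\Phi_L(Q)}$, which reproduce $g^*$ exactly. Beyond the collar we cut these off to $0$ and $1$ respectively.

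Fill this tube as in (a), with $Y=N$ and $v=\sqrt{2u+\Lambda}$ for a large constant $\Lambda$. Since $|\nabla u|^2\leq v^2$, we have $\Delta v\geq(d-1)/v$ and $\nabla^2v\geq S/v$. So \eqref{vcond} holds by Lemma \ref{potential}. In the conformal factor we read $Q$ as $\ep^2u+\rho^2/2$, which is uniformly bounded in $C^2$. Over the collar the filling is exactly $\tilde g$. Thus for small $\ep$, the relative version of Lemma \ref{glue} gives a metric with $\Rc>0$ which equals $\tilde g$ for $\rho\leq L+1$.

Fix such an $\ep$. Each arm now ends near $\rho=2L$. Outside a compact subset of $\{Q<8L^2\}$, our space is the product of the two cones modulo $\Z_{k'}$, with the conformal factor $e^{-2t\Phi_L(r^2/2)}$.

\textbf{Step 4 (Surgery).} The support of $\mu$ is compact, lies in $\{\rho\leq L\}$, and consists of smooth points at which the action is free. To apply Proposition \ref{holes} we need a proper submersion.

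In the initial case, the orbit space of a neighbourhood of each arm is the product of a disc and an interval. We let $\pi$ be an embedding of it into $\R^3$.

In the inductive case, $\mu$ is supported in $U\times\{\rho_0<\rho<L+1\}$ for some $\rho_0>0$. The orbit space of this set is a circle bundle over the box with coordinates $(x^1,\dots,x^{d-1},\rho)$. Let $\Theta\geq0$ be a smooth convex proper function on the box with coordinates $(x^3,\dots,x^{d-1},\rho)$, vanishing near the projection of $\operatorname{supp}\mu$. Then $x^3+\Theta$ is convex and proper, so its only critical value is its minimum. On the set where it exceeds its minimum,
\[
\pi=(x^1,\;x^2,\;x^3+\Theta)
\]
is a submersion which is proper onto its image. That set contains $\operatorname{supp}\mu$, and there $\pi$ defines the same $\Pi$ as before.

Apply Proposition \ref{holes}, dividing the whole space by a further large cyclic group $\Z_{k''}$. We obtain $\Rc>0$ on all of $\{Q<8L^2\}$.

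\textbf{Step 5 (Conclusion).} Put $k=k'k''$, which can be made larger than $k_*$. The circle acts freely outside its fixed set, which has three kinds of components. Those made in Step 4 already satisfy (ii). Those made in Step 3 now have normal cone $\CC/\Z_{k''}$. Finally there is the fixed set of $N\times N'$. Near it the action was the scalar action on the first factor of $\CC^2\times Z$, so its normal cone is now $\CC^2/\Z_k$. We apply Corollary \ref{blowup} to the last two kinds. The circle acts on the resulting line bundles by rotating the fibres, so (ii) holds.

The result is a cap, with $R=4L$ and $F(r)=t\Phi_L(r^2/2)$. Its group at infinity is $\Z_{6k}$ in the initial case and $\Z_{kq_m}$ in the inductive case. This is (i), with $k_2=k$ or $k_{m+1}=k$ respectively.

It remains to check (iii). Dividing by a free action does not change the local structure. The surgeries of Step 4 take place in the smooth part. The blow-ups above leave the factor $Z$ unchanged. In the initial case, the singular set therefore consists of the parts of $\{z_1=0\}$ and $\{z_2=0\}$ beyond the surgeries of Step 3, each closed off smoothly. These are $D_1$ and $D_2$.

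In the inductive case, every point has a neighbourhood modelled on $\R^2\times N$ or on $\R^2\times(\CC^m/\Z_{q_m})$. The first is locally modelled on the second by induction. The second is the local model of $\CC^{m+1}/\Z_{q_{m+1}}$ along its last axis. We define $D_i$ by the old $D_i$ in the parts fibred by $N$, and by $z_i=0$ (equivalently $y_i=0$) elsewhere. These definitions and their co-orientations agree on the overlaps. This proves (iii) and completes the induction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anderson}
Anderson, Michael T.
\newblock Short geodesics and gravitational instantons.
\newblock {\em J. Differential Geom.} \textbf{31} (1990), 265--275.

\bibitem{BM}
Bazaikin, Ya. V.; Matvienko, I. V.
\newblock On the moment-angle manifolds with positive Ricci curvature.
\newblock arXiv:1011.5371.

\bibitem{Besse}
Besse, Arthur L.
\newblock {\em Einstein Manifolds.} Springer, Berlin, 1987.

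\bibitem{Calabi}
Calabi, Eugenio.
\newblock M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.} (4) \textbf{12} (1979), 269--294.

\bibitem{ChanLee}
Chan, Pak-Yeung; Lee, Man-Chun.
\newblock Gap theorem on manifolds with small curvature concentration.
\newblock arXiv:2312.07845.

\bibitem{Cheeger}
Cheeger, Jeff.
\newblock Integral bounds on curvature, elliptic estimates and rectifiability of singular sets.
\newblock {\em Geom. Funct. Anal.} \textbf{13} (2003), 20--72.

\bibitem{CiMu}
Cioranescu, Doina; Murat, Fran\c{c}ois.
\newblock A strange term coming from nowhere.
\newblock In {\em Topics in the Mathematical Modelling of Composite Materials}, Birkh\"auser, Boston, 1997, 45--93.

\bibitem{Colding}
Colding, Tobias H.
\newblock Ricci curvature and volume convergence.
\newblock {\em Ann. of Math.} \textbf{145} (1997), 477--501.

\bibitem{Ehrlich}
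Ehrlich, Paul.
\newblock Metric deformations of curvature. I. Local convex deformations.
\newblock {\em Geom. Dedicata} \textbf{5} (1976), 1--23.

\bibitem{FG}
Fefferman, Charles; Graham, C. Robin.
\newblock {\em The Ambient Metric.} Princeton University Press, 2012.

\bibitem{GaoYau}
Gao, L. Zhiyong; Yau, Shing-Tung.
\newblock The existence of negatively Ricci curved metrics on three manifolds.
\newblock {\em Invent. Math.} \textbf{85} (1986), 637--652.

\bibitem{GW}
Greene, Robert E.; Wu, Hung-Hsi.
\newblock Gap theorems for noncompact Riemannian manifolds.
\newblock {\em Duke Math. J.} \textbf{49} (1982), 731--756.

\bibitem{HW1}
Hang, Fengbo; Wang, Xiaodong.
\newblock On a conjecture of Schroeder and Strake.
\newblock arXiv:math/0703061.

\bibitem{HW2}
Hang, Fengbo; Wang, Xiaodong.
\newblock Rigidity theorems for compact manifolds with boundary and positive Ricci curvature.
\newblock {\em J. Geom. Anal.} \textbf{19} (2009), 628--642.

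\bibitem{HNW}
Hupp, Erik; Naber, Aaron; Wang, Kai-Hsiang.
\newblock Lower Ricci curvature and nonexistence of manifold structure.
\newblock {\em Geom. Topol.} \textbf{29} (2025).

\bibitem{Liu}
Liu, Gang.
\newblock Complete K\"ahler manifolds with nonnegative Ricci curvature.
\newblock arXiv:2404.08537.

\bibitem{Martens}
Martens, Adam.
\newblock Sharpening a gap theorem: nonnegative Ricci and small curvature concentration.
\newblock arXiv preprint, July 2024.

\bibitem{MSY}
Mok, Ngaiming; Siu, Yum-Tong; Yau, Shing-Tung.
\newblock The Poincar\'e--Lelong equation on complete K\"ahler manifolds.
\newblock {\em Compositio Math.} \textbf{44} (1981), 183--218.

\bibitem{Ni}
Ni, Lei.
\newblock An optimal gap theorem.
\newblock {\em Invent. Math.} \textbf{189} (2012), 737--761.

\bibitem{NST}
Ni, Lei; Shi, Yuguang; Tam, Luen-Fai.
\newblock Ricci flatness of asymptotically locally Euclidean metrics.
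\newblock {\em Trans. Amer. Math. Soc.} \textbf{355} (2003), 1933--1959.

\bibitem{Payne}
Payne, Lawrence E.
\newblock Bounds for the maximum stress in the Saint Venant torsion problem.
\newblock {\em Indian J. Mech. Math.}, special issue (1968), 51--59.

\bibitem{SS}
Schroeder, Viktor; Strake, Martin.
\newblock Rigidity of convex domains in manifolds with nonnegative Ricci and sectional curvature.
\newblock {\em Comment. Math. Helv.} \textbf{64} (1989), 173--186.

\bibitem{ShaYang}
Sha, Ji-Ping; Yang, DaGang.
\newblock Positive Ricci curvature on the connected sums of $S^n\times S^m$.
\newblock {\em J. Differential Geom.} \textbf{33} (1991), 127--137.

\bibitem{Tang}
Tangherlini, Frank R.
\newblock Schwarzschild field in $n$ dimensions and the dimensionality of space problem.
\newblock {\em Nuovo Cimento} \textbf{27} (1963), 636--651.

\bibitem{Zhou}
Zhou, Shengxuan.
\newblock A family of $4$-manifolds with nonnegative Ricci curvature and prescribed asymptotic cone.
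\newblock arXiv:2406.02279.

\end{thebibliography}
\end{document}
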